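\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\ep{\varepsilon}
\def\dist{\operatorname{dist}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\cH{\mathcal{H}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cX{\mathcal{X}}

\begin{document}

\title{Coarse embeddability of finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper has two aims. (1) We show that Higman's embedding theorem
is compatible with equivariant coarse embeddings into a Hilbert space:
every finitely generated, recursively presented, a-T-menable group is a
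subgroup of a finitely presented a-T-menable group. (2) We give negative
answers to two questions on finitely presented groups: (a) Does
a-T-menability imply property A? (b) Must a group which is not coarsely
embeddable into $\ell_2$ weakly contain a family of expanders?
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Basic definitions}

All groups are countable and all Hilbert spaces are real. A group is
given a left-invariant metric $d$ with finite balls. The notions below
do not depend on the choice of this metric.

\begin{definition}
A map $f:G\to\ell_2$ is a {\it coarse embedding} if
\[\rho_1(d(g,h))\le\|f(g)-f(h)\|\le\rho_2(d(g,h))\]
for all $g,h\in G$ and some nondecreasing real-valued functions
$\rho_1,\rho_2$ tending to infinity.
\end{definition}

\begin{definition}
A {\it $G$-space} is an affine Hilbert space on which $G$ acts by
isometries. It is {\it proper} if for some (equivalently, every) point
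$o$ and every $R$ the set $\{g:\|go-o\|\le R\}$ is finite. A group is
{\it a-T-menable}, or has the {\it Haagerup property}, if it has a
proper $G$-space.
\end{definition}

An orbit map of a proper $G$-space is a coarse embedding, so
a-T-menability is the equivariant form of coarse embeddability into
$\ell_2$. It is equivalent to the existence of a proper conditionally
negative definite function on $G$. It is also equivalent to the
existence of an orthogonal representation which has almost invariant
vectors and whose matrix coefficients vanish at infinity
\cite[Chapter 2]{CCJJV}. Products of affine Hilbert spaces always carry
the $\ell_2$-metric.

\begin{definition}
A group $G$ has {\it property A} if for all $R,\ep>0$ there are $S>0$
and unit vectors $\xi_g\in\ell_2(G)$, $g\in G$, such that $\xi_g$ is
supported in the ball of radius $S$ about $g$, and
$\|\xi_g-\xi_h\|\le\ep$ whenever $d(g,h)\le R$.
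\end{definition}

\begin{definition}
A finitely generated group is {\it recursively presented} if it has a
presentation with finitely many generators and a recursively enumerable
set of relators.
\end{definition}

We refer to \cite[Chapter IV]{LS77} for HNN extensions and Britton's
lemma, and to \cite{Ser80} for groups acting on trees. The following
permanence results will be used.

\begin{itemize}
\item[(P1)] Free groups and amenable groups are a-T-menable. The
property passes to subgroups, finite direct products, free products and
increasing unions. A group which has an a-T-menable normal subgroup with
amenable quotient is a-T-menable. See \cite[Chapters 1 and 6]{CCJJV}.
\item[(P2)] Coarse embeddability into $\ell_2$ passes to subgroups,
finite direct products and HNN extensions \cite{DG03}. So does property
A \cite{Tu01,Bel03}.
\end{itemize}

\subsection{Some history and motivation}

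M.~Gromov proposed coarse embeddings of groups as an approach to the
Novikov conjecture; M.I.~Ostrovskii \cite{Ost09} surveys the subject
that grew out of this proposal. G.~Yu \cite{Yu00} showed that coarse
embeddability into $\ell_2$ implies the coarse Baum--Connes conjecture,
and he introduced property A as a sufficient condition for
embeddability. For groups, property A is equivalent to exactness of the
reduced $C^*$-algebra \cite{Oza00}. N.~Higson and G.~Kasparov
\cite{HK01} proved the Baum--Connes conjecture with coefficients for
a-T-menable groups.

Fundamental groups of closed manifolds are finitely presented, so this
is the class that matters most for the topological applications. The
known examples which separate the conditions above, however, are built
from infinite presentations.

G.~Higman \cite{Hig61} proved that every recursively presented group is
a subgroup of a finitely presented one. This transfers negative
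statements, such as non-embeddability, to finitely presented groups. To
separate two properties one has to transfer a positive statement as
well. For a-T-menability there is a real difficulty here. Higman's group
is built by HNN extensions, and these can destroy the property: the
group $\Z^2\rtimes F_2$, where $F_2\le SL_2(\Z)$ is free of rank two, is
obtained from $\Z^2$ by two HNN extensions and is not a-T-menable.

\section{Obstructions to embeddability of finitely presented groups}

The classical obstruction to coarse embeddability into $\ell_2$ is the
presence of expanders.

\begin{definition}
A group $G$ {\it weakly contains} a family of expanders with vertex sets
$V_n$ if there are maps $f_n:V_n\to G$ with uniformly bounded Lipschitz
constants such that $\max_{g}|f_n^{-1}(g)|/|V_n|\to0$.
\end{definition}

E.~Guentner and J.~Kaminker \cite{GK04} asked whether this is the only
obstruction. We state their problem in the form in which it appears in
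\cite[Problem 2.3]{Ost09}.

\begin{problem}\label{P:exp}
Suppose that a finitely presented group is not coarsely embeddable into
$\ell_2$. Must it weakly contain a family of expanders?
\end{problem}

G.~Arzhantseva and R.~Tessera gave negative answers to the analogous
questions for graphs of bounded degree \cite{AT15} and for finitely
generated groups \cite{AT19}.

On the other side of the picture, G.~Arzhantseva, E.~Guentner and
J.~\v Spakula \cite{AGS12} found a space with bounded geometry which
embeds coarsely into $\ell_2$ and fails property A. D.~Osajda
\cite{Osa20}, continuing joint work with Arzhantseva \cite{AO14},
constructed finitely generated a-T-menable groups without property A.
These groups have infinite graphical presentations, which leaves the
following question.

\begin{problem}\label{P:A}
Does every finitely presented a-T-menable group have property A?
\end{problem}

Our main result is a general way of passing from recursive presentations
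to finite ones.

\begin{theorem}\label{T:main}
Every finitely generated recursively presented group $G$ is a subgroup
of a finitely presented group $H$ with the following properties.
\begin{itemize}
\item[(a)] If $G$ is a-T-menable, then so is $H$.
\item[(b)] If $G$ is coarsely embeddable into $\ell_2$, then so is $H$.
If $G$ has property A, then so does $H$.
\item[(c)] If $G$ has an a-T-menable normal subgroup with a-T-menable
quotient, then so does $H$.
\end{itemize}
\end{theorem}

Finitely generated subgroups of finitely presented groups are
recursively presented. Hence {\it a finitely generated group embeds into
a finitely presented a-T-menable group if and only if it is recursively
presented and a-T-menable.} In Section \ref{S:ex} we apply Theorem
\ref{T:main} to the groups of \cite{Osa20} and \cite{AT19}, and answer
both problems.

\begin{theorem}\label{T:A}
There exists a finitely presented a-T-menable group without property A.
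\end{theorem}

Such a group embeds coarsely into $\ell_2$ and satisfies the
Baum--Connes conjecture with coefficients, but its reduced $C^*$-algebra
is not exact.

\begin{theorem}\label{T:exp}
There exists a finitely presented group which is not coarsely embeddable
into $\ell_2$ and does not weakly contain any family of expanders. It
can be chosen to be an extension of one a-T-menable group by another.
\end{theorem}

\begin{remark}
Part (b) of Theorem \ref{T:main} follows formally from (P2) and the
shape of Higman's construction, and it may be known to specialists. The
substance of the theorem is (a), which to the best of our knowledge is
new.
\end{remark}

The proof has two steps. In Section \ref{S:HNN} we show that the HNN
extension used in the last step of Higman's proof, the ``rope trick'',
preserves a-T-menability if the associated subgroup is a retract in a
weak, local sense. In Section \ref{S:fp} we encode a presentation of $G$
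in such a way that only subgroups of this kind occur.

\section{A-T-menability of HNN extensions}\label{S:HNN}

\begin{definition}\label{D:LR}
Let $\rho$ be a homomorphism from a group $K$ to an amenable group, and
let $K^0=\ker\rho$. A subgroup $L\le K$ is a {\it local retract} (with
respect to $\rho$) if for every finitely generated $J\le K^0$ there are
a finite index subgroup $J'\le J$ containing $J\cap L$ and a
homomorphism $r:J'\to L$ which is the identity on $J\cap L$.
\end{definition}

Conjugates of a local retract are local retracts, because $K^0$ is
normal. A finite index subgroup $L'$ of a local retract $L$ is also a
local retract: replace $J'$ by $r^{-1}(L')$.

\begin{proposition}\label{P:rope}
Let $K$ and $G$ be a-T-menable groups, let $L\le K$ be a local retract,
and let $\phi:L\to G$ be a homomorphism. Then the HNN extension
\begin{equation}\label{E:rope}
H=\big\langle K\times G,\ s\ \big|\
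s^{-1}(\ell,1)s=(\ell,\phi(\ell)),\ \ell\in L\big\rangle
\end{equation}
is a-T-menable.
\end{proposition}

When $K=L=G=F_2$ and $\phi$ is the identity, $H$ is the
Formanek--Procesi group, whose a-T-menability was proved by F.~Gautero
\cite{Gau12}. Our first lemma glues Hilbert spaces along a tree. This
method is due to \'S.R.~Gal \cite{Gal04}; we prove the version that we
need.

\begin{lemma}\label{L:tree}
Let $\cH$ be a proper $B$-space and let $o\in\cH$. For $i=1,\dots,n$ let
$\theta_i:C_i\to C_i'$ be an isomorphism between subgroups of $B$, and
let $\cA_i,\cA_i'$ be nonempty closed affine subspaces of $\cH$,
invariant under $C_i$ and $C_i'$ respectively. Suppose that
\begin{itemize}
\item[(i)] there are surjective isometries $U_i:\cA_i\to\cA_i'$ with
$U_i(ca)=\theta_i(c)U_i(a)$ for $c\in C_i$ and $a\in\cA_i$;
\item[(ii)] for every $R$, only finitely many cosets $bC_i$ satisfy
$\dist(o,b\cA_i)\le R$, and only finitely many cosets $bC_i'$ satisfy
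$\dist(o,b\cA_i')\le R$.
\end{itemize}
Then the group
$N=\langle B,s_1,\dots,s_n\mid s_i^{-1}cs_i=\theta_i(c),\ c\in C_i\rangle$
is a-T-menable.
\end{lemma}

\begin{proof}
Let $T$ be the Bass--Serre tree of $N$. Its vertices are the cosets
$hB$, and the edge $hC_i$ joins $hB$ to $hs_iB$. Assign to $v=hB$ a copy
$\cH_v=\{h\cdot a:a\in\cH\}$ of $\cH$, with the rule
$hb\cdot a=h\cdot ba$. Along the edge $e=hC_i$ identify $h\cdot a$ with
$hs_i\cdot U_ia$ for $a\in\cA_i$, and call the common subspace $\cH_e$.
By (i) this does not depend on the representative $h$. The group $N$
acts on the whole system.

We place all these spaces in one affine Hilbert space. Put $v_0=B$. For
$v\ne v_0$ let $e(v)$ be the first edge on the path from $v$ to $v_0$,
and let $W_v$ be the space of vectors of $\cH_v$ orthogonal to
$\cH_{e(v)}$. In $\cH_{v_0}\times\bigoplus_{v\ne v_0}W_v$ we realize
$\cH_v$ as $\cH_{e(v)}+W_v$, by induction on the distance from $v_0$.

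Given an edge $e$, let $W^e$ be the sum of the $W_v$ over the vertices
separated from $v_0$ by $e$. The spaces at these vertices lie in
$\cH_e+W^e$. The spaces at all other vertices lie in one affine subspace
which contains $\cH_e$ and is orthogonal to $W^e$. Therefore, if $p$ and
$p'$ belong to spaces on different sides of $e$, and $P_e$ is the
orthogonal projection onto $\cH_e$, then
\[\|p-p'\|^2=\|p-P_ep\|^2+\|P_ep-p'\|^2.\]
Now let $p\in\cH_v$ and $p'\in\cH_{v'}$, and let $e_1,\dots,e_k$ be the
path from $v$ to $v'$. Put $p_0=p$ and $p_j=P_{e_j}p_{j-1}$. By
induction,
\begin{equation}\label{E:chain}
\|p-p'\|^2=\sum_{j=1}^k\|p_j-p_{j-1}\|^2+\|p_k-p'\|^2 .
\end{equation}
Each term on the right is computed inside a single vertex space, without
reference to $v_0$. So the distances are $N$-invariant, and
\[\psi(h)=\|h\cdot o-1\cdot o\|^2+d_T(hv_0,v_0)\]
is a conditionally negative definite function on $N$.

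Suppose that $\psi(h)\le R^2$, and apply \eqref{E:chain} to $p=1\cdot o$
and $p'=h\cdot o$. Then $k\le R^2$, and each step of the chain has
length at most $R$. Condition (ii) holds with any point in place of $o$.
Hence, once $e_1,\dots,e_{j-1}$ and $p_{j-1}$ are known, there are
finitely many possibilities for $e_j$, and $e_j$ determines $p_j$. Thus
there are finitely many possibilities for the pair $(hv_0,p_k)$. Since
$\|h\cdot o-p_k\|\le R$ and $\cH$ is proper, each of them leaves
finitely many possibilities for $h$. So $\psi$ is proper.
\end{proof}

In \eqref{E:rope} the two associated subgroups act very differently,
since one of them moves the coordinate in $G$ and the other does not. To
satisfy (i) we need a $G$-space which absorbs an additional proper
factor.

\begin{lemma}\label{L:drift}
An a-T-menable group $G$ has a proper $G$-space $\cE$ containing points
$p_1,p_2,\dots$ such that
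\[\sum_n\|p_{n+1}-p_n\|^2<\infty,\qquad
\sum_n\|gp_n-p_n\|^2<\infty\quad(g\in G).\]
\end{lemma}

\begin{proof}
Let $\pi$ be a representation on $V$ with almost invariant vectors and
with coefficients vanishing at infinity. Choose unit vectors $\xi_k$
such that, for every $g$, we have $\|\pi(g)\xi_k-\xi_k\|\le2^{-k}$ for
all large $k$. Let $G$ act on $\cE=\bigoplus_{k\ge1}V$ by
\[g(v_k)_k=\big(\pi(g)(v_k+k\xi_k)-k\xi_k\big)_k .\]
For each $k$, the $k$-th coordinate of $g0$ has norm at least $k$ for
all but finitely many $g$. So $\cE$ is proper.

Put $p_n=(-k\min\{1,n/k^4\}\xi_k)_k\in\cE$. For $n\ge k^4$ the $k$-th
coordinates of $p_{n+1}-p_n$ and $gp_n-p_n$ vanish. For $n<k^4$ their
norms are at most $k^{-3}$ and $k\|\pi(g)\xi_k-\xi_k\|$ respectively.
The two sums are therefore bounded by $\sum_k k^{-2}$ and
$\sum_k k^6\|\pi(g)\xi_k-\xi_k\|^2$.
\end{proof}

Let $\cE^\infty$ be the set of sequences $u=(u_n)$ in $\cE$ with
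$\sum\|u_n-p_n\|^2<\infty$. Convergence of the second sum in Lemma
\ref{L:drift} makes $\cE^\infty$ a $G$-space under the diagonal action.
Convergence of the first sum gives
\begin{equation}\label{E:shift}
(u_1,u_2,u_3,\dots)\in\cE^\infty\iff(u_1,u_3,u_4,\dots)\in\cE^\infty .
\end{equation}

\begin{lemma}\label{L:finite}
Let $K$ and $G$ be a-T-menable and let $J,L_1,\dots,L_n$ be subgroups of
$K$. Put $C_i=J\cap L_i$. Suppose that for each $i$ there are a finite
index subgroup $J_i\le J$ containing $C_i$ and a homomorphism
$r_i:J_i\to L_i$ which is the identity on $C_i$. Then, for any
homomorphisms $\phi_i:L_i\to G$, the group
\begin{equation}\label{E:N}
\big\langle J\times G,\ s_1,\dots,s_n\ \big|\
s_i^{-1}(c,1)s_i=(c,\phi_i(c)),\ c\in C_i\big\rangle
\end{equation}
is a-T-menable.
\end{lemma}

\begin{proof}
Let $\cX$ be a proper $K$-space with a base point $o$. Let $L_i$ act on
$\cX\times\cE^\infty$, on the second factor through $\phi_i$. Consider
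the induced $J$-space
\[\cF_i=\{f:J\to\cX\times\cE^\infty\ :\
f(y'y)=r_i(y')f(y)\text{ for }y'\in J_i,\ y\in J\}.\]
Here $J$ acts by right translations, and the metric is the $\ell_2$-sum
over the finite set $J_i\backslash J$. As a $J_i$-space, $\cF_i$ is a
product of two factors. The first is given by evaluation at $1$; it is
$\cX\times\cE^\infty$, with $J_i$ acting through $r_i$. The second
collects the other cosets.

Put $\cH=\cX\times\cE\times\prod_i\cF_i$, where $J$ acts on $\cX$ and on
the $\cF_i$, and $G$ acts on $\cE$. This is a proper
$(J\times G)$-space. Fix $i$ and write $r,\phi,C$ for $r_i,\phi_i,C_i$.
Points of $\cH$ can be written as $(a,v,b,u,z)$, where $a,b\in\cX$,
$v\in\cE$, $u\in\cE^\infty$, and $z$ stands for the remaining factors.
In these coordinates $(y,g)\in J_i\times G$ acts by
\[(y,g)(a,v,b,u,z)=\big(ya,\ gv,\ r(y)b,\ \phi(r(y))u,\ yz\big).\]
Define
\[\cA=\{a=b,\ v=p_1,\ u_1=u_2\},\qquad \cA'=\{a=b,\ v=u_1\}.\]
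These subspaces are invariant under $C\times1$ and
$C'=\{(c,\phi(c)):c\in C\}$ respectively. Define $U:\cA\to\cA'$ by
\[U\big(a,p_1,a,(u_1,u_1,u_3,u_4,\dots),z\big)
=\big(a,u_1,a,(u_1,u_3,u_4,\dots),z\big).\]
By \eqref{E:shift} this is a bijection. It is an isometry, since $u_1$
occurs twice on each side. It intertwines $(c,1)$ with $(c,\phi(c))$.
This is condition (i) of Lemma \ref{L:tree}.

We check (ii), using a base point $\mathbf o$ with $a=b=o$, $v=p_1$ and
$u=(p_n)$. Suppose that $(y,g)^{-1}\mathbf o$ is within distance $R$ of
$\cA$ or of $\cA'$. Since $J_i$ has finite index in $J$, we may assume,
after increasing $R$, that $y\in J_i$. Comparing the coordinates $a$ and
$b$ we get
\[\|y^{-1}o-r(y)^{-1}o\|\le2R.\]
So $yr(y)^{-1}$ lies in a finite subset of $K$. This element determines
the coset $yC$: if $yr(y)^{-1}=y'r(y')^{-1}$, then
$y^{-1}y'=r(y)^{-1}r(y')\in J\cap L_i=C$.

Multiplying $(y,g)$ on the right by an element of $C\times1$ in the case
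of $\cA$, or of $C'$ in the case of $\cA'$, we may therefore assume that
$y$ belongs to a fixed finite set. In the two cases we have,
respectively,
\[\|g^{-1}p_1-p_1\|\le R\qquad\text{or}\qquad
\|g^{-1}p_1-\phi(r(y))^{-1}p_1\|\le2R.\]
Since $\cE$ is proper, only finitely many $g$ are possible. Thus Lemma
\ref{L:tree} applies.
\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{P:rope}}]
Extend $\rho$ to $H$ by sending $G$ and $s$ to the identity. By (P1) it
suffices to show that the finitely generated subgroups of the kernel of
this extension are a-T-menable.

The kernel is generated by $K^0$, $G$ and the elements $k^{-1}sk$,
$k\in K$. For $\ell\in L$ we have $\ell^{-1}s\ell=s\phi(\ell)^{-1}$. So
it is enough to use one $k$ from each double coset $LkK^0$. Consequently
every finitely generated subgroup of the kernel lies in a group
\[N_1=\langle J,G,s_1,\dots,s_n\rangle,\qquad s_i=k_i^{-1}sk_i,\]
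where $J\le K^0$ is finitely generated and the double cosets $Lk_iK^0$
are distinct.

Put $L_i=k_i^{-1}Lk_i$ and $\phi_i(\ell)=\phi(k_i\ell k_i^{-1})$. The
$L_i$ are local retracts, so the group \eqref{E:N} is a-T-menable by
Lemma \ref{L:finite}. It maps onto $N_1$. We show that this map is
injective.

Take a reduced word in \eqref{E:N} and substitute $s_i=k_i^{-1}sk_i$.
Suppose that the resulting word is not reduced in $H$. Then the original
word contains either a subword $s_i^{-1}(y,g)s_j$ with
$(k_iyk_j^{-1},g)\in L\times1$, or a subword $s_i(y,g)s_j^{-1}$ with
$(k_iyk_j^{-1},g)$ in the graph of $\phi$. In both cases
$k_i\in Lk_jK^0$. Hence $i=j$ and $y\in J\cap L_i$. Moreover $g=1$ in
the first case and $g=\phi_i(y)$ in the second. So the original word was
not reduced, a contradiction. Injectivity now follows from Britton's
lemma.
\end{proof}

\section{Embeddings into finitely presented groups}\label{S:fp}

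In this section we prove Theorem \ref{T:main}. Write
$G=\langle c_1,\dots,c_d\mid w_0,w_1,\dots\rangle$, where $n\mapsto w_n$
is computable. As in the proof of Higman's theorem by S.~Aanderaa and
D.E.~Cohen \cite{AC80}, we represent a computation by affine maps
between arithmetic progressions, and these maps by stable letters.

\subsection{A graph on the integers}

By an {\it instruction} $e$ we mean integers $i_e,j_e$, positive
integers $m_e,n_e$, and a word $g_e$ in $c_1^{\pm1},\dots,c_d^{\pm1}$. A
finite set $E$ of instructions defines a graph $\cG$ with vertex set
$\Z$. For each $e\in E$ and $\nu\in\Z$ it has an edge labelled $e$ from
$i_e+m_e\nu$ to $j_e+n_e\nu$.

Let $\Theta$ be the connected component of $0$ in $\cG$. Paths may
traverse edges in either direction, so the label of a path is a word $w$
in $E^{\pm1}$. We write $g(w)$ for the result of substituting $g_e$ for
$e$ in $w$.

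\begin{lemma}\label{L:machine}
The set $E$ can be chosen so that:
\begin{itemize}
\item[(i)] there is a map $\gamma:\Theta\to G$ with $\gamma(0)=1$ and
$\gamma(z')=\gamma(z)g_e$ for every edge of $\Theta$ labelled $e$ from
$z$ to $z'$;
\item[(ii)] for every $n$ there is a closed path at $0$ whose label $w$
satisfies $g(w)=w_n$.
\end{itemize}
\end{lemma}

\begin{proof}
We use a deterministic register machine with states $0,\dots,N-1$ and
$l$ registers. A move adds $1$ to a register, or subtracts $1$ from a
positive register, or detects that a register is zero, and then passes
to a new state. Some moves also print a letter $c_a^{\pm1}$. Let $v_n$
be the configuration with state $0$ and contents $(n,0,\dots,0)$.

Register machines compute all recursive functions \cite{Min67}. So there
is a machine which has no move from $v_0$ and which, started at
$v_{n+1}$, prints $w_n$ and arrives at $v_n$.

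Let $q_1=2,q_2,\dots,q_l$ be distinct primes. Represent the contents
$(a_1,\dots,a_l)$ by $k=\prod q_b^{a_b}$, and identify a pair
$(a,k)\in\{0,\dots,N-1\}\times\Z$ with the integer $a+N(k-1)$. Then
$v_0=0$. The three kinds of moves become
\[(a,k)\mapsto(a',q_bk),\qquad(a,q_bk)\mapsto(a',k),\qquad
(a,k)\mapsto(a',k)\ \text{ for }q_b\nmid k.\]
We let $k$ range over all integers. Splitting the last map according to
the residue of $k$, we obtain finitely many instructions. For each of
them $g_e$ is the printed letter, or the empty word if nothing is
printed.

We add the {\it shortcuts} $(0,k)\mapsto(0,k/2)$, where $k$ is even and
not divisible by $q_2,\dots,q_l$. Splitting according to the residue of
$k$ modulo $q_1\cdots q_l$, we again get finitely many instructions. For
these $g_e$ is empty.

Along an edge, in either direction, $k$ is unchanged or is multiplied or
divided by some $q_b$. So all vertices of $\Theta$ are configurations of
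the machine. Its edges are moves of the machine and shortcuts from
$v_{n+1}$ to $v_n$.

Every configuration has at most one outgoing move, and $v_0$ has none.
Hence the configurations connected to $v_0$ by moves form a tree. This
tree contains all $v_n$, so $\Theta$ consists of the tree and the
shortcuts. Define $\gamma$ by integrating the $g_e$ along the tree from
$v_0$. Then $\gamma(v_n)=\gamma(v_{n+1})w_n=\gamma(v_{n+1})$ in $G$, so
the required identity holds for the shortcuts too. This proves (i). For
(ii), go from $v_0$ to $v_{n+1}$ along shortcuts, follow the computation
to $v_n$, and return along shortcuts.
\end{proof}

\subsection{Two local retracts}

Fix $E$ as in Lemma \ref{L:machine}. Put $\tilde e=x^{i_e}ex^{-j_e}$ and
define
\begin{align*}
\Gamma&=\langle x,E\mid e^{-1}x^{m_e}e=x^{n_e},\ e\in E\rangle,\\
K&=\langle\Gamma,t\mid t\tilde e=\tilde et,\ e\in E\rangle .
\end{align*}
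Thus $K$ is the HNN extension of $\Gamma$ which centralizes
$\Psi=\langle\tilde e:e\in E\rangle$. Let $L=\langle E,t\rangle\le K$
and $t_z=x^{-z}tx^z$. The relations give
\begin{equation}\label{E:tz}
e^{-1}t_ze=t_{z'}\quad\text{for every edge labelled $e$ from $z$ to $z'$.}
\end{equation}
Indeed, if $z=i_e+m_e\nu$ and $z'=j_e+n_e\nu$, then
$x^ze=\tilde ex^{z'}$. In particular $t_z\in L$ for all $z\in\Theta$.

Let the affine group ${\rm Aff}(\Q)$ act on $\Q$ on the right. Define
$\rho=(\rho',\rho'',\rho''')$ from $K$ to
${\rm Aff}(\Q)\times{\rm Aff}(\Q)\times\Z$ by sending $t$ to the
identity and putting
\begin{align*}
\rho(x)&=\big(z\mapsto z+1,\ \ z\mapsto z+1,\ \ 0\big),\\
\rho(e)&=\big(z\mapsto j_e+\tfrac{n_e}{m_e}(z-i_e),\ \
z\mapsto\tfrac{n_e}{m_e}z,\ \ 1\big).
\end{align*}
The relations of $K$ are respected, and $A=\rho(K)$ is solvable. We
write $\bar y=\rho(y)$, and we let $A$ act on $\Q$ through its first
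coordinate. The groups $\rho'(\Psi)$ and $\rho''(L)$ fix $0$. Together
with the third coordinate this gives
\begin{equation}\label{E:disj}
\rho(\Psi)\cap\langle\bar x\rangle=\rho(L)\cap\langle\bar x\rangle=\{1\},
\qquad \rho(e),\rho(\tilde e)\notin\langle\bar x\rangle .
\end{equation}

\begin{lemma}\label{L:retract}
With respect to $\rho$, the subgroup $\Psi$ is a local retract of
$\Gamma$, and $L$ is a local retract of $K$. Moreover, $L$ has the
presentation with generators $E$ and $t_z$ $(z\in\Theta)$, and with the
relations \eqref{E:tz} for the edges of $\Theta$.
\end{lemma}

The action constructed in the proof is modelled on the canonical
completion and retraction of F.~Haglund and D.T.~Wise \cite{HW08}.

\begin{proof}
Let $\tilde L$ be the group given by the presentation in the statement,
with generators denoted by $e$ and $\tau_z$. Let $\eta:\tilde L\to L$ be
the natural surjection, and write $\bar\lambda=\rho(\eta(\lambda))$ for
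$\lambda\in\tilde L$. We define a right action of $K$ on
$\Omega=\tilde L\times A$. For $(\lambda,\alpha)\in\Omega$ put
\[\beta=\bar\lambda^{-1}\alpha\in A,\qquad z=0\cdot\beta^{-1}\in\Q .\]
For $e\in E$ let
\[\iota_e(\lambda,\alpha)=
\begin{cases}
(\lambda e,\alpha)&\text{if }\beta\in\langle\bar x^{m_e}\rangle,\\
(\lambda e^{-1},\alpha)&\text{if }\beta\in\bar e^{-1}\langle\bar x^{m_e}\rangle,\\
(\lambda,\alpha)&\text{otherwise.}
\end{cases}\]
By \eqref{E:disj} the first two cases are disjoint. The map $\iota_e$
interchanges them and is an involution. The generators of $K$ act as
follows:
\begin{itemize}
\item $x$ replaces $\alpha$ by $\alpha\bar x$;
\item $e$ applies $\iota_e$ and then replaces $\alpha$ by $\alpha\bar e$;
\item $t$ replaces $\lambda$ by $\lambda\tau_z$ if $z\in\Theta$, and
does nothing otherwise.
\end{itemize}
These maps are bijections; for $t$ this is because it does not change
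$\beta$.

\medskip\noindent{\sc The relations.}
The map $\iota_e$ commutes with the action of $x^{m_e}$, so the relation
$x^{m_e}e=ex^{n_e}$ holds on $\Omega$. Next,
\[(\lambda,\alpha)\tilde e=(\lambda\kappa,\alpha\rho(\tilde e)),\]
where $\kappa\in\{e,e^{-1},1\}$ depends only on $\beta$. Since
$\rho(\tilde e)$ fixes $0$, this step changes $z$ to
$z'=z\cdot\bar\kappa$. There are three cases.

If $\kappa=e$, then $\beta\bar x^{i_e}\in\langle\bar x^{m_e}\rangle$.
Hence $z\in i_e+m_e\Z$, and $\cG$ has an edge labelled $e$ from $z$ to
$z'$. If $\kappa=e^{-1}$, then
$\bar e\beta\bar x^{i_e}\in\langle\bar x^{m_e}\rangle$. Hence
$z'\in i_e+m_e\Z$, and $\cG$ has an edge labelled $e$ from $z'$ to $z$.
If $\kappa=1$, then $z'=z$.

In all cases $z\in\Theta$ if and only if $z'\in\Theta$, and then
$\tau_z\kappa=\kappa\tau_{z'}$. So $t$ and $\tilde e$ commute on
$\Omega$, and we have an action of $K$.

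\medskip\noindent{\sc The presentation.}
The action of $K$ commutes with the left action
$\mu(\lambda,\alpha)=(\mu\lambda,\bar\mu\alpha)$ of $\tilde L$, which
preserves $\beta$. On the set where $\beta=1$ we have
\[(\lambda,\bar\lambda)e=(\lambda e,\bar\lambda\bar e),\qquad
(\lambda,\bar\lambda)t=(\lambda\tau_0,\bar\lambda).\]
As $\Theta$ is connected, $E$ and $\tau_0$ generate $\tilde L$.
Therefore
\begin{equation}\label{E:id}
(1,1)\eta(\lambda)=(\lambda,\bar\lambda)\qquad(\lambda\in\tilde L).
\end{equation}
Thus $\eta$ is injective, and from now on we identify $\tilde L$ with
$L$.

\medskip\noindent{\sc The retraction.}
Let $J\le\ker\rho$ be finitely generated. For $y\in J$ write
$(1,1)y=(r(y),1)$. The action of $K$ descends to $\rho(L)\times A$. Let
$J'$ be the stabilizer of $(1,1)$ in $J$ for the descended action; thus
$J'=\{y\in J:\rho(r(y))=1\}$. For $y,y'\in J'$ we have
\[(1,1)yy'=\big(r(y)(1,1)\big)y'=r(y)\big((1,1)y'\big)=(r(y)r(y'),1).\]
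So $r:J'\to L$ is a homomorphism. By \eqref{E:id}, $J'$ contains
$J\cap L$ and $r$ is the identity on $J\cap L$.

It remains to show that $\rho(r(y))$ takes finitely many values on $J$,
so that $J'$ has finite index. Represent a finite symmetric generating
set of $J$ by words in $x,E,t$, and let $D\subset A$ be the finite set
of images of their prefixes. Apply a product of these words to $(1,1)$,
one letter at a time. Since the words lie in $\ker\rho$, the coordinate
$\alpha$ stays in $D$. The element $\bar\lambda$ changes only when some
$\iota_e$ acts nontrivially. Immediately afterwards
\[\bar\lambda\in\alpha\langle\bar x\rangle\quad\text{or}\quad
\bar\lambda\bar e^{-1}\in\alpha\langle\bar x\rangle,
\qquad\text{with }\alpha\in D.\]
By \eqref{E:disj}, a coset $\alpha\langle\bar x\rangle$ contains at most
one element of $\rho(L)$. So $\bar\lambda$ takes finitely many values.

\medskip\noindent{\sc The subgroup $\Psi$.}
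In the generators $x$ and $\tilde e$, the group $\Gamma$ has the
defining relations $\tilde e^{-1}x^{m_e}\tilde e=x^{n_e}$. Repeat the
argument with $\tilde e$ in place of $e$, with the free group on the
$\tilde e$ in place of $\tilde L$, and with $t$ omitted. Without $t$,
the only facts about $\rho$ that were used are those in \eqref{E:disj},
and they hold for $\Psi$ as well.
\end{proof}

\subsection{The finite presentation}

\begin{proof}[Proof of Theorem {\rm\ref{T:main}}]
Let $\sigma$ be the involution in $(G\times G)\rtimes\Z/2\Z$ which
interchanges the two factors. By Lemma \ref{L:machine}(i) and the
presentation in Lemma \ref{L:retract}, the formulas
\[\chi(e)=(g_e,1),\qquad
\chi(t_z)=(\gamma(z),1)^{-1}\sigma\,(\gamma(z),1)\]
define a homomorphism $\chi:L\to(G\times G)\rtimes\Z/2\Z$. The subgroup
$L'=\chi^{-1}(G\times G)$ has index two in $L$, so it is a local retract
of $K$. It is generated by $E$, $t^{-1}Et$ and $t^2$. Let $\phi:L'\to G$
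be the first coordinate of $\chi$. Then
\[\phi(e)=g_e,\qquad\phi(t^{-1}et)=1,\qquad\phi(t^2)=1.\]
We define
\[H=\big\langle K\times G,\ s\ \big|\
s^{-1}(\ell,1)s=(\ell,\phi(\ell)),\ \ell\in L'\big\rangle .\]
This is an HNN extension of $K\times G$, so it contains $G$.

The group $H$ is generated by $x,t,s,E,c_1,\dots,c_d$. It is defined by
the relators $w_n$ together with the following finitely many relations:
\begin{gather*}
e^{-1}x^{m_e}e=x^{n_e},\qquad[t,\tilde e]=1,\qquad
[c_a,x]=[c_a,t]=[c_a,e]=1,\\
s^{-1}es=eg_e,\qquad[s,t^{-1}et]=1,\qquad[s,t^2]=1.
\end{gather*}
We show that these relations imply $w_n=1$. Let $w$ be the label of the
closed path in Lemma \ref{L:machine}(ii). By \eqref{E:tz},
$w=t^{-1}wt$. Hence $w$ is a product of the elements $t^{-1}e^{\pm1}t$,
and so it commutes with $s$. On the other hand,
$s^{-1}ws=w\,g(w)=ww_n$. Thus $w_n=1$, and $H$ is finitely presented.

\medskip
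(a) The map $\rho$ is injective on $\langle x\rangle$. So the kernel of
$\rho|_\Gamma$ acts freely on the Bass--Serre tree of $\Gamma$, and is
therefore free. By (P1), $\Gamma$ is a-T-menable. Proposition
\ref{P:rope}, applied to $\Psi\le\Gamma$ with the trivial group in place
of $G$, shows that $K$ is a-T-menable. A second application, to
$L'\le K$ and $\phi$, shows that $H$ is a-T-menable if $G$ is.

\medskip
(b) The group $K$ is obtained from $\Z$ by finitely many HNN extensions,
and $H$ is an HNN extension of $K\times G$. Both assertions follow from
(P2).

\medskip
(c) Suppose that $M$ is normal in $G$ and that $M$ and $G/M$ are
a-T-menable. Define $H_1$ in the same way as $H$, with $G/M$ in place of
$G$ and with $\phi$ taken modulo $M$. By Proposition \ref{P:rope}, $H_1$
is a-T-menable.

The kernel of the natural surjection $H\to H_1$ meets $K\times G$ in
$1\times M$. So it acts on the Bass--Serre tree of $H$ with trivial edge
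stabilizers, and its vertex stabilizers are conjugates of $M$. It is
therefore a free product of a free group and at most countably many
copies of $M$. By (P1) it is a-T-menable.
\end{proof}

\section{Groups without property A and groups without expanders}\label{S:ex}

We need the following three published results.

\begin{itemize}
\item[(R1)] \cite[Theorem 2]{Osa20} There is a finitely generated group
$Q$ which acts properly on a CAT(0) cube complex, and hence is
a-T-menable, but does not have property A.
\item[(R2)] \cite[Theorem 1 and Section 3]{AT19} One can choose $Q$ as
in (R1), and a quotient $Q_0$ of $Q$, so that the permutational wreath
product $W=\big(\bigoplus_{Q_0}\Z/2\Z\big)\rtimes Q$ is not coarsely
embeddable into $\ell_2$.
\item[(R3)] \cite[Proposition 2]{AT15} Suppose that a finitely generated
group has a normal subgroup such that both this subgroup and the
quotient embed coarsely into $\ell_2$. Then the group does not weakly
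contain any family of expanders.
\end{itemize}

The constructions in (R1) and (R2) are effective, and we explain why.
The relators of $Q_0$, and those of $Q$, are the labels of the cycles in
a sequence of finite labelled graphs. So it suffices to compute these
graphs.

For $Q_0$ they are explicit Ramanujan Cayley graphs of groups
$PGL_2(q)$, with Osajda's small cancellation labelling. This labelling
can be computed one graph at a time; see the remark at the end of
\cite[Section 2.3]{Osa20}.

For $Q$ each of these graphs is replaced by an iterated
$\Z/2\Z$-homology covering, with the lifted labelling; see
\cite[Section 6]{Osa20} and \cite[Section 2.2]{AT19}. The number of
iterations only has to make the girth large compared with the size of
the base graph and of the coverings chosen earlier, as required by the
explicit inequalities of \cite[Definition 5.1]{Osa20}. Such a number can
be computed. Thus we may take $Q$ and $Q_0$ to be recursively presented,
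on the same generators.

The group $W$ is generated by $Q$ and an involution $a$. The further
relations are $[a,h^{-1}ah]=1$ for all $h\in Q$, and $[a,h]=1$ for all
$h$ which become trivial in $Q_0$. So $W$ is recursively presented too.

\begin{proof}[Proof of Theorem {\rm\ref{T:A}}]
Apply Theorem \ref{T:main}(a) to $Q$. The resulting finitely presented
group is a-T-menable. It contains $Q$, so it does not have property A.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{T:exp}}]
The group $W$ has an abelian normal subgroup with quotient $Q$. By
Theorem \ref{T:main}(c), $W$ is contained in a finitely presented group
$H$ which has an a-T-menable normal subgroup with a-T-menable quotient.
By (R2), $H$ is not coarsely embeddable into $\ell_2$. By (R3), it does
not weakly contain any family of expanders.
\end{proof}

Our construction gives no control over finiteness properties beyond
finite presentability. M.~Sapir \cite{Sap14} proved a version of
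Higman's theorem which preserves asphericity, but we do not know whether
it can be combined with Proposition \ref{P:rope}.

\begin{problem}
Is there a closed aspherical manifold whose fundamental group is
a-T-menable and does not have property A?
\end{problem}

\end{document}
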